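\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Hyp}{\mathbb H}
\newcommand{\Mod}{\mathbb M}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dd}{\mathrm d}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{prob}{Classification Problem}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{maincor}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Moving spheres without symmetry]{Moving spheres without symmetry and the Yamabe problem on noncompact manifolds}
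\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the symmetry and Liouville theorems of Caffarelli, Gidas and Spruck to manifolds with a lower Ricci curvature bound, in every dimension and with no assumption at infinity. If $N$ is a closed Einstein manifold with $\Ric=\dim N-1$, other than the round sphere, then every metric of constant positive scalar curvature conformal to $N\times\Hyp^{k+1}$ has conformal factor constant along $N$. In particular, all solutions on a nonflat Ricci-flat cone are radial. The same method shows that $\R^m$ is the only complete manifold with $\Ric\geq0$ on which $-\Delta u=u^{(m+2)/(m-2)}$ has a positive solution.
\end{abstract}

\maketitle

\section{Introduction}

Every conformal class on a closed manifold contains a metric of constant scalar curvature, but there are very few classes in which one can describe \emph{all} such metrics. The classical descriptions come from two tools. Obata's identity \cite{obata} applies to closed Einstein manifolds. The method of moving planes or spheres \cite{cgs,lizhu} also handles noncompact manifolds and singular solutions, but it requires conformal reflections. Neither tool settles the following question on a noncompact manifold without symmetries.

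\begin{prob}
Let $(M,g)$ be a complete connected Riemannian manifold of dimension $m\geq3$, and let $J\in\R$. Describe the positive solutions of
\begin{equation}\label{eq:main}
-\Delta u+\tfrac{m-2}{2}\,J\,u=\tfrac{m(m-2)}{4}\,u^{\frac{m+2}{m-2}},\qquad \Delta=\diver\nabla.
\end{equation}
\end{prob}

When $g$ has scalar curvature $2(m-1)J$, equation \eqref{eq:main} says that $u^{4/(m-2)}g$ has scalar curvature $m(m-1)$.

The model case is the singular Yamabe problem on $\Sph^m\setminus\Sph^k$, which is conformal to $\Sph^{m-k-1}\times\Hyp^{k+1}$. For $k=0$, Caffarelli, Gidas and Spruck \cite{cgs} proved that singular solutions are constant on the spherical factor, and Schoen \cite{schoen} deduced the list of all solutions on $\Sph^{m-1}\times\Sph^1$. For $k\geq1$ the reflection argument again reduces the problem to the hyperbolic factor, where solutions are plentiful. Bettiol, Piccione and Santoro \cite{bps} found uncountably many periodic ones for $k=1$; see \cite{bp} for higher $k$. Their bifurcation argument works on $N\times\Sigma$, with $\Sigma$ a hyperbolic surface, for many closed manifolds $N$ besides the sphere.

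For such $N$ there are no reflections, and it is not clear whether the solutions that come from the second factor are the only ones. The question arises already on $N\times\Sph^1$ with $N$ Einstein, cf.\ \cite[\S3]{afp}. Symmetrization answers it for minimizers, see Petean \cite{petean} and Henry and Petean \cite{hp}. Dolbeault, Esteban and Loss \cite{del} treated solutions of finite energy on $N\times\R$.

The situation is similar for the other theorem of \cite{cgs}, the classification of entire solutions on $\R^m$. Gidas and Spruck \cite{gs} showed that the subcritical equation has no positive solution on any complete manifold with $\Ric\geq0$. In the critical case one expects solutions only on $\R^m$. This was proved under energy or decay assumptions by Catino and Monticelli \cite{cm} and by Fogagnolo, Malchiodi and Mazzieri \cite{fmm}. Without such assumptions it was proved for $m=3$ in \cite{cm}, and for $m\leq5$ by Ciraolo, Farina and Polvara \cite{cfp}. We know of no unconditional result for $m\geq6$.

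This paper gives a version of the method of moving spheres that uses only a lower bound on Ricci curvature, and applies it to both questions.

\begin{mainthm}
Let $u$ be a smooth positive solution of \eqref{eq:main} on a complete connected manifold $M$ of dimension $m\geq3$.
\begin{enumerate}
\item[(A)] Suppose that $M=N^a\times X^b$ is a Riemannian product, with $a\geq2$, $b\geq1$,
\[
\Ric_N\geq a-1,\qquad \Ric_X\geq-(b-1),\qquad J=\tfrac{a-b}{2}.
\]
If $N$ is not isometric to the unit sphere, or if $X$ is compact, then $u$ is constant along $N$, and $|\nabla\log u|\leq\frac{m-2}{2}$.
\item[(B)] Suppose that $\Ric_M\geq0$ and $J=0$. Then $M$ is isometric to $\R^m$, and $u(x)=\big(\frac{2\lambda}{\lambda^2+|x-x_0|^2}\big)^{(m-2)/2}$ for some $\lambda>0$ and $x_0\in\R^m$.
\end{enumerate}
\end{mainthm}

Nothing is assumed about the growth or energy of $u$, the completeness of the conformal metric, or the sectional curvature and injectivity radius of $M$. The exception in (A) cannot simply be dropped, since most round metrics on $\Sph^m\setminus\Sph^{b-1}\cong\Sph^a\times\Hyp^b$ depend on the first factor. If the Ricci bounds are equalities, then \eqref{eq:main} is the Yamabe equation, and we obtain:

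\begin{maincor}
Let $N^a$, $a\geq2$, be a closed connected Einstein manifold with $\Ric=a-1$, other than the unit sphere.
\begin{enumerate}
\item[(i)] The conformal factors of constant positive scalar curvature on $N\times\Hyp^{k+1}$ are exactly those on $\Sph^a\times\Hyp^{k+1}$ that are constant on $\Sph^a$. The same holds with $\Hyp^{k+1}$ replaced by any of its quotients. In particular, Schoen's list for $\Sph^a\times\Sph^1$ is also the complete list for $N\times\Sph^1$.
\item[(ii)] On the Ricci-flat cone $\big((0,\infty)\times N,\ \dd\rho^2+\rho^2g_N\big)$, every conformal metric of constant positive scalar curvature has radial conformal factor.
\item[(iii)] A complete Ricci-flat manifold other than $\R^m$, $m\geq3$, has no conformal metric of constant positive scalar curvature, complete or not.
\end{enumerate}
\end{maincor}

The proof starts from a reformulation of the reflection argument. Write $u=e^{-(m-2)\varphi/2}$, and let $s$ and $r$ be the distances between two points $x,y\in\Sph^a\times\Hyp^b$ in the two factors. The inequalities between $u$ and its Kelvin transforms, in all spheres of a given size, combine into the single inequality
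\begin{equation}\label{eq:intro}
\cosh\big(\varphi(x)-\varphi(y)\big)\leq(1+B)\cosh r-B\cos s,
\end{equation}
where $B>0$ is large for small spheres. This inequality no longer mentions reflections, so it makes sense on any product. For $B=0$ it says that $u$ is constant on the first factor. We show that it obeys a maximum principle under the Ricci bounds in (A). The key is to move $x$ and $y$ with speeds proportional to $e^{\varphi(x)}$ and $e^{\varphi(y)}$, which cancels the nonlinear term exactly.

Maximum principles for functions of two points are a well-known tool, see Brendle \cite{brendle}. Our use of second variation along a geodesic follows Andrews and Clutterbuck \cite{ac}, whose two points move with equal speeds. The remaining difficulty is that the best constant $B$ in \eqref{eq:intro} may be infinite or not attained. We overcome it by finding a compact region that the point $y$ cannot leave. In case (B) this gives a Harnack inequality of the type introduced by Schoen, and the proof ends with Obata's identity in the form used in \cite{cfp}.

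Section~\ref{sec:two} contains the two-point inequality and its barriers. In Section~\ref{sec:traps} we prove the maximum principle and the localization result (Proposition~\ref{prop:trap}). The Main Theorem and its Corollary are proved in Section~\ref{sec:proof}, which ends with remarks on the cases that remain open.

\section{A two-point inequality}\label{sec:two}

Throughout, $\nu=\frac{m-2}{2}$ and $u=e^{-\nu\varphi}$, so that \eqref{eq:main} becomes
\begin{equation}\label{eq:phi}
\Delta\varphi-\nu|\nabla\varphi|^2+J=\tfrac m2\,e^{-2\varphi}.
\end{equation}
We treat the two cases of the Main Theorem together, and write $d$ for the distance in $M$.

In case (A), let $s$ and $r$ be the distances in $N$ and $X$, so $d^2=s^2+r^2$. By the theorems of Myers and Cheng \cite{cheng}, $\diam N\leq\pi$, with equality only for the unit sphere. We set
\[
\Mod=\Sph^a\times\Hyp^b,\qquad Q=\big([0,\pi]\times[0,\infty)\big)\setminus\{0\},\qquad \Gamma=\cosh r-\cos s.
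\]
In case (B) there is no variable $s$, and we set $r=d$, $\Mod=\R^m$, $Q=(0,\infty)$ and $\Gamma=r^2/2$.

A function on $Q$ will be viewed both as a function of pairs of distinct points of $M$, and as a function on the model $\Mod\setminus\{o\}$ that is invariant under the rotations about a base point $o$. We call it \emph{smooth} if it is smooth on $\Mod\setminus\{o\}$, and \emph{admissible} if it is also positive and nondecreasing in $s$ and $r$.

\subsection{Second variation}
In case (A), consider the unit vector
\[
e=\sqrt{2/\Gamma}\,\big(\sin\tfrac s2\cosh\tfrac r2,\ \cos\tfrac s2\sinh\tfrac r2\big)
\]
in the $(s,r)$-plane. Write $w_e=\dd w(e)$ and $w_{ee}=\nabla^2w(e,e)$, and define
\begin{equation}\label{eq:E}
\begin{aligned}
\cE[w]={}&(\cosh w-1)\,\Delta_\Mod w+2w_{ee}-(a-1)\tan\tfrac s2\;w_s+(b-1)\tanh\tfrac r2\;w_r\\
&-\sinh w\,\big(\nu|\nabla w|^2-J\big).
\end{aligned}
\end{equation}
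Here $\Delta_\Mod w=w_{ss}+w_{rr}+(a-1)\cot s\,w_s+(b-1)\coth r\,w_r$, and the expression is extended to the edges of $Q$ by continuity. In case (B), define
\[
\cE[w]=(\cosh w-1)\,\Delta_\Mod w+2w_{rr}-\nu\sinh w\;w_r^2.
\]

\begin{lemma}\label{lem:two}
Let $w$ be admissible, $x\neq y$, and $0\leq\delta\leq1$. Let $\psi$ be smooth near $y$, with $\psi(y)=0$, $|\nabla\psi(y)|\leq\delta$ and $\Delta\psi(y)\leq\delta$. Suppose that
\[
\varphi(x')-\varphi(y')\leq w(x',y')+\psi(y')+\delta\big(d(x,x')^2+d(y,y')^2\big)
\]
for $(x',y')$ near $(x,y)$, with equality at $(x,y)$. Then, at this pair,
\[
\cE[w]\geq-C\delta\,(1+|\nabla w|)\cosh w,\qquad C=C(m).
\]
In case \textup{(B)}, if we only assume $\Ric\geq-\delta$ and $|J|\leq\delta$, the same holds with $C(1+r)$ in place of $C$.
\end{lemma}

\begin{proof}
Consider case (A), first with $0<s<\pi$ and $r>0$. Choose minimizing geodesics from $y$ to $x$ in both factors, and identify $T_yM$ with $T_xM$ by parallel transport. The two unit tangent vectors span a plane, which we identify with the $(s,r)$-plane. Since $w$ is nondecreasing, the hypothesis remains true if $s$ and $r$ are replaced by the lengths of varied curves. The cut locus therefore plays no role.

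First variation gives $\nabla\varphi(x)=\nabla w$ and $\nabla\varphi(y)=\nabla w-\nabla\psi$. Put $\alpha=e^{w/2}$. As $w=\varphi(x)-\varphi(y)$, we have $\alpha^2e^{-2\varphi(x)}=\alpha^{-2}e^{-2\varphi(y)}$, and \eqref{eq:phi} yields
\begin{equation}\label{eq:cancel}
\alpha^2\Delta\varphi(x)-\alpha^{-2}\Delta\varphi(y)=2\sinh w\,\big(\nu|\nabla w|^2-J\big)+O\big(\delta(1+|\nabla w|)\big).
\end{equation}

We now make $m$ variations, in each of which $x$ and $y$ move along geodesics. In the first two, their velocities are $(\alpha e,-\alpha^{-1}e)$ and $(\alpha e^\perp,\alpha^{-1}e^\perp)$, where $e^\perp$ is a unit normal to $e$ in the $(s,r)$-plane. The pair of lengths changes linearly, with velocity $(\alpha+\alpha^{-1})e$ or $(\alpha-\alpha^{-1})e^\perp$. The second derivatives of $w$ add up to
\begin{equation}\label{eq:block}
2(\cosh w-1)(w_{ss}+w_{rr})+4w_{ee}.
\end{equation}

Next, let $E$ range over $a-1$ orthonormal parallel fields normal to the geodesic in $N$. Use the variation fields $jE$, where $j''+j=0$, $j(0)=\alpha^{-1}$ and $j(s)=\alpha$. The first variations of length vanish, and the second variations add up to
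\[
\int_0^s\big((a-1)j'^2-\Ric_N\,j^2\big)\leq(a-1)\,jj'\big|_0^s=2(a-1)\,\frac{\cosh w\cos s-1}{\sin s}.
\]
This enters with the factor $w_s\geq0$. In the same way, using $j''=j$, the $b-1$ normal directions in $X$ contribute at most $2(b-1)w_r(\cosh w\cosh r-1)/\sinh r$.

Together with \eqref{eq:block}, these terms add up to twice the first line of \eqref{eq:E}. The velocities of $x$ form an orthogonal basis of length $\alpha$, and those of $y$ one of length $\alpha^{-1}$. Hence the second derivatives of $\varphi(x')-\varphi(y')$ add up to \eqref{eq:cancel}. The terms containing $\psi$ and $\delta$ contribute at most $C\delta\cosh w$, which proves the inequality.

If $s=0$, take any unit vector of $TN$ as the $s$-direction. In each of the other $a-1$ directions, move both points along the same geodesic with speeds $\alpha$ and $\alpha^{-1}$. Since $w$ is even in $s$, each contributes $2(\cosh w-1)w_{ss}$, which is the limit of the previous expression. The case $r=0$ is identical. If $s=\pi$, then $N=\Sph^a$ and $w$ is even about $\pi$. Moving the two points in opposite senses along a great circle gives $2(\cosh w+1)w_{ss}$, again the correct limit.

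In case (B), use one tangential variation with velocities $(\alpha,-\alpha^{-1})$, and $m-1$ normal variations with $j$ affine. The weaker hypotheses add at most $\delta\,w_r\int_0^rj^2+2\delta\sinh w\leq2\delta(1+rw_r)\cosh w$.
\end{proof}

\subsection{Exact solutions}
For $B>0$, define an admissible function $\omega_B$ by
\begin{equation}\label{eq:omega}
\cosh\omega_B=\cosh r+B\,\Gamma\quad\text{in case (A)},\qquad \cosh\omega_B=1+B\,\Gamma\quad\text{in case (B)}.
\end{equation}

\begin{lemma}\label{lem:exact}
$\cE[\omega_B]=0$ for every $B>0$.
\end{lemma}

\begin{proof}
Write $\omega=\omega_B$. In case (B), $\omega_r=\frac2r\tanh\frac\omega2$ and $\omega_{rr}=-\frac12\omega_r^2\tanh\frac\omega2$. Thus $(\cosh\omega-1)\omega_r/r$ and $-(\cosh\omega+1)\omega_{rr}$ both equal $\frac12\omega_r^2\sinh\omega$, and the claim follows.

In case (A), put $A=1+B$ and
\[
\Omega=\cosh\omega=A\cosh r-B\cos s,\qquad \Omega^+=A\cosh r+B\cos s,\qquad W=\Omega^2-1.
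\]
Then $G:=|\nabla\Omega|^2=\Omega\Omega^+-A-B$, and $\sinh\omega\cdot\cE[\omega]=I_1+I_2$, where
\begin{align*}
I_1&=(a-1)B(\Omega\cos s-1)+(b-1)A(\Omega\cosh r-1)-\nu G+JW,\\
I_2&=(\Omega-1)\big(\Omega^+-\Omega G/W\big)+2\Omega_{ee}-2\Omega\,\Omega_e^2/W.
\end{align*}
Since $2B(\Omega\cos s-1)=G-W$ and $2A(\Omega\cosh r-1)=G+W$, we have $I_1=0$.

Let $p=1+\cos s$ and $q=1+\cosh r$, so that $\Gamma=q-p$ and $\Omega+1=Aq-Bp$. The first term of $I_2$ equals $2AB\Gamma/(\Omega+1)$, and the definition of $e$ gives
\[
2\Gamma\,\Omega_e^2=pq\,(\Omega-1)^2,\qquad 2\Gamma\,\Omega_{ee}=pq\,(\Omega-2)+2(Ap-Bq).
\]
Therefore
\[
\tfrac12\,\Gamma(\Omega+1)\,I_2=AB(q-p)^2+(Aq-Bp)(Ap-Bq)-pq=\big((A-B)^2-1\big)pq=0.\qedhere
\]
\end{proof}

We record some consequences of \eqref{eq:omega}, uniform for $B$ in compact subsets of $(0,\infty)$. The function $\partial_B\omega_B=\Gamma/\sinh\omega_B$ is comparable to $\min\{d,1\}$. The quantities $\nabla\omega_B$, $\nabla\partial_B\omega_B$ and $\partial_B^2\omega_B$ are bounded on $Q$. Near the origin, $\omega_B=O(d)$ and $\nabla^2\omega_B=O(1/d)$.

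\subsection{Barriers}
The solutions $\omega_B$ can be perturbed into strict supersolutions outside any open set. By a \emph{target} we mean a nonempty open set $O\subset Q$, which in case (B) is required to contain all large $r$.

\begin{lemma}\label{lem:barrier}
Let $B_*>0$ and let $O$ be a target. There are $\theta\in(0,B_*/4)$, $c>0$ and a smooth function $f$ on $Q$, equal to $-d^2$ near the origin and to $r$ for large $r$, with the following property. For $|B-B_*|\leq3\theta$ and all small $\eps>0$, the function $w=\omega_B+\eps f$ is admissible and
\[
\cE[w]\leq-c\,\eps\cosh w\quad\text{on }Q\setminus O.
\]
\end{lemma}

\begin{proof}
Let $f_0$ be any smooth function with the stated behavior at both ends, and put $w=\omega_B+\eps f_0$. Near the origin, Lemma~\ref{lem:exact} gives $\cE[w]=-4\eps+O(\eps d^2)$.

In case (A), we have $\omega_B=r+\log(1+B)+O(e^{-r})$ in $C^2(\Mod)$ as $r\to\infty$, and
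\[
\frac{\cE[w]}{\cosh w}=\Delta_\Mod w-\nu|\nabla w|^2+J+\frac{E_1}{\cosh w}+(1-\tanh w)E_2,
\]
where $E_1$, $E_2$ and their $\eps$-derivatives are bounded. For $0\leq\eps\leq1$, the $\eps$-derivative of this expression is $b-1-2\nu(1+\eps)+O(re^{-r})\leq1-a+O(re^{-r})$. Since $a\geq2$, the desired inequality holds for large $r$. In case (B), large $r$ lie in $O$. It remains to correct $f_0$ on a compact set.

Let $\cL$ be the linearization of $\cE$ at $\omega_{B_*}$. It is the restriction to invariant functions of a rotation invariant, locally uniformly elliptic operator on $\Mod\setminus\{o\}$ with locally bounded coefficients. Indeed, the only unbounded coefficient in \eqref{eq:E} is $\tan\frac s2$. Near $s=\pi$, the term $-\tan\frac s2\,w_s$ is a bounded positive multiple of the Hessian eigenvalue $\cot s\,w_s$.

Call $z\in\Mod\setminus\{o\}$ \emph{good} if there is $f_z\in C_c^\infty(\Mod\setminus\{o\})$ such that, outside $O$, we have $\cL f_z\leq0$ everywhere and $\cL f_z\leq-1$ near $z$. The good points form an open set containing $O$. This set is also closed, by Hopf's argument. Let $z$ lie in a small ball of radius $\rho$ about a good point $z'$. The bump function $-\exp\big(-\Lambda/(\rho^2-d(z',\cdot)^2)\big)$ is a strict supersolution in this ball, outside a neighborhood of $z'$ that shrinks as $\Lambda\to\infty$. Adding a large multiple of $f_{z'}$ shows that $z$ is good.

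By connectedness, all points are good. Add to $f_0$ a large multiple of a finite sum of functions $f_z$, averaged over the rotations. This gives $f$ with $\cL f<0$ on $Q\setminus O$, and $f=f_0$ outside a compact set. On compact sets the desired inequality now follows from Lemma~\ref{lem:exact} by continuity. Finally, $|f_s|\leq C\partial_s\omega_B$ and $|f_r|\leq C\partial_r\omega_B$ on $Q$, so $w$ is admissible for small $\eps$.
\end{proof}

\section{Propagation and localization}\label{sec:traps}

For $x\neq y$, define
\[
\cB(x,y)=\inf\big\{B>0:\varphi(x)-\varphi(y)\leq\omega_B(x,y)\big\},\qquad \cB(y)=\sup_{x\neq y}\cB(x,y).
\]
Letting $x\to y$, we find $|\nabla\varphi|^2\leq1+\cB$ in case (A) and $|\nabla\varphi|^2\leq\cB$ in case (B). Since $e^{\omega_B}\geq B\Gamma$, we also have
\begin{equation}\label{eq:decay}
\cB(x,y)\geq B>0\quad\Longrightarrow\quad u(x)\leq u(y)\,\big(B\,\Gamma(x,y)\big)^{-\nu}.
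\end{equation}

\subsection{The maximum principle}
A pair at which $\cB$ is almost maximal can be moved into any target, unless $y$ reaches the boundary first.

\begin{proposition}\label{prop:prop}
Let $B_*$, $O$ and $\theta$ be as in Lemma~\ref{lem:barrier}. Given $\eta\in(0,\theta)$ and $R>0$, there is $L>0$ with the following property. Let $K\subset M$ be closed, let $U$ be a neighborhood of $\partial K$, and suppose that $\cB\leq B_*+\theta$ on $K$. Let $y_0\in K$, $d(x_0,y_0)\leq R$ and $\cB(x_0,y_0)\geq B_*-\theta$. Then there is a pair $(x,y)$ with
\[
y\in K,\qquad d(y,y_0)\leq L,\qquad \cB(x,y)\geq\cB(x_0,y_0)-\eta,
\]
such that either $y\in U$, or the distances between $x$ and $y$ lie in $O$.

In case \textup{(B)} with $O=(R,\infty)$, it suffices to assume that $\Ric\geq-\delta$ and $|J|\leq\delta$, and that $\cB(x,y)\leq B_*+\theta$ whenever $y\in K$ and $d(x,y)\leq R+1$. The pair found then has $d(x,y)\leq R+1$. The constants $L$ and $\delta>0$ depend only on the dimensions, $B_*$, $O$, $\eta$ and $R$.
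\end{proposition}

\begin{proof}
Let $I=[B_*-3\theta,B_*+3\theta]$ and $w_t=\omega_t+\eps f$ for $t\in I$. We have $f\geq-C\min\{d,1\}$ on $Q$, and $|f|\leq C_R\min\{d,1\}$ where $d\leq R$. So we may fix $\eps$ such that Lemma~\ref{lem:barrier} applies and
\[
w_t\geq\omega_{t-\eta/3}\ \text{ on }Q,\qquad w_t\leq\omega_{t+\eta/3}\ \text{ where }d\leq R.
\]
Let $\psi=\delta\big(\sqrt{1+d(y_0,\cdot)^2}-1\big)$, where $\delta$ will be chosen much smaller than $\eps$. By Laplacian comparison, at each point $\psi$ has a smooth upper support function with gradient and Laplacian at most $C\delta$.

Consider the triples $(x,y,t)$ with $x\neq y\in K$, $t\in I$ and $\varphi(x)-\varphi(y)\geq w_t(x,y)$. Each satisfies $\cB(x,y)\geq t-\eta/3$, hence $t\leq B_*+2\theta$. Let $t_0$ be the supremum of $t-\psi(y)$ over these triples. The pair $(x_0,y_0)$ shows that $t_0\geq\cB(x_0,y_0)-\eta/3$.

Take a maximizing sequence $(x_i,y_i,t_i)$. For large $i$ we have $\cB(x_i,y_i)\geq\cB(x_0,y_0)-\eta$ and $\psi(y_i)\leq6\theta$. The latter gives $d(y_i,y_0)\leq L:=1+6\theta/\delta$. The $x_i$ are bounded as well, because $w_t-\omega_{B_*+\theta}\to\infty$ as $r\to\infty$. Pass to a limit $(x,y,t)$, where $t=t_0+\psi(y)$ lies in the interior of $I$. If $y\in\partial K$, or if $x\neq y$ and their distances lie in $O$, then $(x_i,y_i)$ is the required pair for large $i$. Suppose neither holds. By the definition of $t_0$,
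\begin{equation}\label{eq:touch}
\varphi(x')-\varphi(y')\leq w_{t_0+\psi(y')}(x',y')\quad\text{for }(x',y')\text{ near }(x,y).
\end{equation}

Suppose $x\neq y$. Then equality holds at $(x,y)$. Let $\bar\psi$ be an upper support function of $\psi$ at $y$. By Taylor's formula in $t$, the right side of \eqref{eq:touch} is at most
\[
w_t(x',y')+\lambda\big(\bar\psi(y')-\bar\psi(y)\big)+C\delta\big(d(x,x')^2+d(y,y')^2\big),
\]
where $\lambda=\partial_t\omega_t(x,y)\in(0,C]$. Lemma~\ref{lem:two} gives $\cE[w_t]\geq-C\delta\cosh w_t$. For small $\delta$, this contradicts Lemma~\ref{lem:barrier}.

Suppose $x=y$. We may assume that the directions from $y_i$ to $x_i$ converge to a unit vector $\xi$. Then $\dd\varphi(\xi)\geq|\xi|_t$, where $|\xi|_t^2=t+|\xi_X|^2$ in case (A) and $|\xi|_t^2=t$ in case (B). Apply \eqref{eq:touch} to $x'=\exp_y(h\xi/2)$ and $y'=\exp_y(-h\xi/2)$. The left side is odd in $h$, so
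\[
h|\xi|_t+O(h^3)\leq h|\xi|_t-\eps h^2+C\delta h^2+O(h^3)\quad\text{as }h\searrow0.
\]
This is again a contradiction for small $\delta$.

For the last assertion, use only triples with $d(x,y)\leq R+1$. A limit pair outside $O$ has $d\leq R$, so \eqref{eq:touch} still holds near it, and the last part of Lemma~\ref{lem:two} applies.
\end{proof}

Call a closed set $K\subset M$ a \emph{trap} if $0<\sup_K\cB<\infty$, and $\sup_U\cB<\sup_K\cB$ for some neighborhood $U$ of $\partial K$. In particular, $M$ itself is a trap whenever $0<\sup_M\cB<\infty$.

\begin{corollary}\label{cor:target}
If $K$ is a trap and $O$ is a target, then there is a pair $(x,y)$ whose distances lie in $O$, with $y\in K$ and $\cB(x,y)\geq\frac12\sup_K\cB$.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:prop} with $B_*=\sup_K\cB$. Choose $(x_0,y_0)$ and $\eta$ so that $\cB(x_0,y_0)-\eta$ exceeds both $B_*-\theta$ and $\sup_U\cB$. This excludes $y\in U$.
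\end{proof}

\subsection{Lower bounds}
To construct traps, we need to know that $u$ cannot be large at many points and still decay at the fastest possible rate.

\begin{lemma}\label{lem:lower}
Let $D\subset M$ be a bounded open set, $p_1,\dots,p_n\in D$ and $c>0$. If $u\geq c\sum_i\Gamma(\cdot,p_i)^{-\nu}$ on $\partial D$, then this holds on $M\setminus D$. In particular, $\cB$ is locally bounded.
\end{lemma}

\begin{proof}
On the model, $\Delta\Gamma^{-\nu}=\nu J\,\Gamma^{-\nu}$. Let $\nu'=\max\{0,-J\}$, which is less than $\nu$, and let $h=(\cosh r)^{-\nu'}$. If $J<0$, then $\Delta_\Mod h=-\nu'h\,\big(b-(\nu'+1)\tanh^2r\big)\leq\nu Jh$. If $J\geq0$, then $h=1$ and the same inequality is trivial.

For small $\eps>0$, the function $\Gamma^{-\nu}-\eps h$ is nonincreasing in $s$ and $r$ wherever it is positive. For bounded $r$ this is clear, and for large $r$ it follows from $\nu/\Gamma>\nu'/\cosh r$. By Laplacian comparison, the compactly supported function
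\[
F=c\sum_i\big(\Gamma^{-\nu}-\eps h\big)_+(\cdot,p_i)
\]
satisfies $\Delta F\geq\nu JF$ in the support sense away from the $p_i$. Since $\Delta u<\nu Ju$, the ratio $F/u$ has no positive local maximum there. Hence $F\leq u$ on $M\setminus D$, and we let $\eps\to0$.

Taking $n=1$, we get $e^{\varphi(x)-\varphi(y)}\leq C\,\Gamma(x,y)$ for $y$ in a compact set and $d(x,y)\geq1$. This bounds $\cB(x,y)$ for such pairs. Closer pairs are controlled by the local Lipschitz constant of $\varphi$.
\end{proof}

\subsection{Existence of traps}
The next result replaces the usual blow-up analysis. It takes no limits of manifolds, so collapsing causes no difficulty.

\begin{proposition}\label{prop:trap}
In case \textup{(A)}, assume that $\sup_M\cB=\infty$. In either case, let $0<B'<\sup_M\cB$. Then there are $B\geq B'$ and a compact trap $K$ such that
\[
\sup_K\cB\geq B/2\qquad\text{and}\qquad \sup_Ku\leq C(m)\,B^{\nu/2}.
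\]
\end{proposition}

\begin{proof}
For each integer $j\geq1$, start at a point $y$ with $\cB(y)\geq B'$, and also $\cB(y)\geq j$ in case (A). If the closed ball of radius $j\,\cB(y)^{-1/2}$ about $y$ contains a point where $\cB>(1+1/j)\cB(y)$, move to that point and repeat. The total distance traveled is finite and $\cB$ is locally bounded, so the process stops at some point $y_j$. Let $B_j=\cB(y_j)$.

Replace $g$, $u$, $\Gamma$ and $J$ by $B_jg$, $B_j^{-\nu/2}u$, $B_j\Gamma$ and $J/B_j$. This preserves \eqref{eq:main}, and now $\Ric\geq-o(1)$ and $J=o(1)$ as $j\to\infty$. Put $\beta=\cB/B_j$. On the closed ball of radius $j$ about $y_j$, we have $\beta\leq1+1/j$ and $|\nabla\varphi|\leq2$. Each statement below is meant for $j$ large in terms of its parameters, and $c$, $C$ denote positive constants that depend only on $m$.

First, $u\leq C_1$ on the ball of radius $j-1$, with $C_1=C_1(m)$. Indeed, for $z$ in this ball, $u+2u(z)\,d(z,\cdot)^2$ has a local minimum within distance $1$ of $z$. There $-\Delta u\leq Cu(z)$ and $u$ is comparable to $u(z)$, so \eqref{eq:main} bounds $u(z)$.

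For $T\geq2$, call $z$ a \emph{$T$-peak} if $d(z,y_j)\leq j/2$, and $\beta(x,z)\geq\frac12$ for some $x$ with $d(x,z)\geq T$.

\smallskip
\emph{Step 1. For each $\gamma>0$ there is an integer $n(\gamma)$, independent of $T$, with the following property. If $z$ is a $T$-peak, there do not exist $n(\gamma)$ points where $u\geq\gamma u(z)$, whose distances to $z$ are at most $T/2$ and differ pairwise by at least $1$.}

Let $p_1,\dots,p_n$ be such points, ordered by their distance to $z$, so that $d(p_i,p_l)\geq|i-l|$. Let $D$ be the union of the balls of radius $\frac14$ about them. On $\partial D$ we have $u\geq c\gamma u(z)$. Since $\Gamma\geq cd^2$ and $m\geq3$, we also have $\sum_i\Gamma(\cdot,p_i)^{-\nu}\leq C\log(n+1)$ there. Lemma~\ref{lem:lower} gives
\begin{equation}\label{eq:many}
u\geq\frac{c\,\gamma\,u(z)}{\log(n+1)}\sum_{i=1}^n\Gamma(\cdot,p_i)^{-\nu}\quad\text{on }M\setminus D.
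\end{equation}
Evaluate this at the point $x$ in the definition of a peak. There $\Gamma(x,p_i)\leq C\,\Gamma(x,z)$.\footnote{In case (A), before rescaling, $\Gamma$ is comparable to $\cosh d-1$, and $d(p_i,z)\leq\min\{1,\frac12d(x,z)\}$ for large $j$.} Comparing with \eqref{eq:decay}, we get $\gamma n\leq C\log(n+1)$, which bounds $n$.

\smallskip
\emph{Step 2. Let $n_1=n(\frac12)$ and $T_1=2n_1+2$. There is $c_1=c_1(m)>0$ such that $u\geq c_1$ at every $T_1$-peak.}

Let $z$ be a $T_1$-peak. By Step 1, $u<u(z)/2$ on the sphere of some radius $\rho\in\{1,\dots,n_1\}$ about $z$. Choose $z'$ with $d(z,z')=\rho+1$. For large $\Lambda=\Lambda(m)$, the function $\zeta=e^{-\Lambda d(z',\cdot)}$ satisfies $\Delta\zeta\geq c$ in the support sense on the ball of radius $\rho$ about $z$. The function $u+\frac12u(z)\zeta$ has an interior maximum in this ball. At that point,
\[
c\,u(z)\leq-\Delta u\leq C\,u(z)^{\frac{m+2}{m-2}}+o(1)\,u(z),
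\]
which proves the claim.

\smallskip
\emph{Step 3. For each $T\geq2$ there is $\theta_T\in(0,\frac14)$, and for each $\eta\in(0,\theta_T)$ there is $L$, such that the following holds. Every $z$ with $d(z,y_j)\leq j/3$ and $\beta(z)>1-\theta_T$ lies within distance $L$ of a $T$-peak $z'$ with $\beta(z')\geq\beta(z)-\eta$.}

Let $2\theta_T$ be the constant $\theta$ of Lemma~\ref{lem:barrier} for case (B), with $B_*=1$ and $O=(T,\infty)$. Choose $x$ with $\beta(x,z)>\max\{1-\theta_T,\beta(z)-\eta/3\}$. If $d(x,z)\geq T$, take $z'=z$.

Otherwise, note that $\cosh\omega_{tB_j}=1+(t+o(1))\,d^2/2$, uniformly for $0<t\leq3$ and $d\leq T+1$. So on pairs with $d(x,y)\leq T+1$ and $d(y,y_j)\leq j$, the function $\beta$ differs by $o(1)$ from the function $\cB$ of case (B), computed in the rescaled metric. Apply the last part of Proposition~\ref{prop:prop}, with $R=T$, with $\eta/3$ in place of $\eta$, and with $K$ the closed ball of radius $j$ about $y_j$. Since $L$ is independent of $j$, the point $z'$ it provides is far from $\partial K$. Hence $z'$ is the required $T$-peak.

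\smallskip
\emph{Step 4. Conclusion.} Let $\theta_1=\theta_{T_1}$, and let $L_1$ be given by Step 3 for $T=T_1$ and $\eta=\theta_1/2$. Set
\[
n_2=n(c_1/C_1),\qquad \rho_i=i\,(2L_1+3),\qquad T_2=2\rho_{n_2+1}.
\]
Step 3, applied to $y_j$, gives a $T_2$-peak $z$ at bounded distance from $y_j$, with $\beta(z)\geq1-\theta_1/2$. Consider the shells $U_i=\{|d(z,\cdot)-\rho_i|<1\}$ for $1\leq i\leq n_2$.

Suppose that each $U_i$ contains a point where $\beta>1-\theta_1$. By Step 3, there are $T_1$-peaks $p_i$ with $|d(z,p_i)-\rho_i|<L_1+1$. By Step 2, $u(p_i)\geq c_1\geq(c_1/C_1)u(z)$. This contradicts Step 1.

Thus $\beta\leq1-\theta_1$ on some $U_i$, and the closed ball $K$ of radius $\rho_i$ about $z$ is a trap. Undoing the rescaling gives the stated bounds with $B=B_j$.
\end{proof}

\section{Proof of Main Theorem}\label{sec:proof}

Consider first case (A). If $N$ is not the unit sphere, then $\diam N<\pi$, and we take $O=\{s>\diam N\}$. If $X$ is compact, we take $O=\{r>\diam X\}$. Either way, $O$ is a target that no pair of points attains. By Corollary~\ref{cor:target}, there are no traps. Proposition~\ref{prop:trap} then implies that $\cB$ is bounded, and since $M$ is not a trap, $\cB\equiv0$. Letting $B\to0$ in \eqref{eq:omega}, we obtain
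\[
\varphi(x)-\varphi(y)\leq r(x,y)\quad\text{for all }x,y\in M.
\]
So $u$ is constant along $N$, and $|\nabla\log u|\leq\nu$.

Now consider case (B). Constants do not solve \eqref{eq:main}, so $\sup_M\cB>0$. Fix $p\in M$ and let
\[
\ell=\liminf_{x\to\infty}\,u(x)\,d(x,p)^{m-2}.
\]
Take $B$ and $K$ from Proposition~\ref{prop:trap}, and apply Corollary~\ref{cor:target} with $O=(R,\infty)$ and $R\to\infty$. This shows that $M$ is noncompact and, by \eqref{eq:decay}, that
\begin{equation}\label{eq:harnack}
\ell\leq C\,B^{-\nu}\sup_Ku\leq C\,B^{-\nu/2}.
\end{equation}

Inequality \eqref{eq:harnack} has three consequences.
\begin{itemize}
\item \emph{$|\nabla\varphi|$ is bounded.} Indeed, $\ell>0$ by Lemma~\ref{lem:lower}, while $B$ can exceed any number less than $\sup_M\cB$. So $\cB$ is bounded.
\item \emph{$u\to0$ at infinity.} Otherwise, $u$ is bounded below at infinitely many points whose distances to $p$ differ pairwise by at least $1$. The proof of \eqref{eq:many} then gives $\ell\geq c\,n/\log(n+1)$ for all $n$, which is impossible.
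\item \emph{$\int_M|\Delta u|<\infty$.} As $u$ is positive and strictly superharmonic, $M$ has a minimal positive Green's function $G$, and $u(x)\geq\int_MG(x,\cdot)\,|\Delta u|$. By \cite{cy}, the heat kernel of $M$ dominates the Euclidean one, so $G\geq c\,d^{2-m}$. Fatou's lemma gives $c\int_M|\Delta u|\leq\ell$.
\end{itemize}

These facts allow us to integrate Obata's identity. Put
\[
v=e^\varphi,\qquad P=\frac{1+|\nabla v|^2}{v},\qquad S=\nabla^2v-\tfrac12P\,g.
\]
Equation \eqref{eq:phi} says that $S$ is trace-free. Differentiating, we find $\nabla P=2S(\nabla v)/v$ and $\diver S=(m-1)S(\nabla v)/v+\Ric(\nabla v)$. Since $u^2=v^{2-m}$, it follows that
\[
\diver(u^2\nabla P)=2v^{1-m}\big(|S|^2+\Ric(\nabla v,\nabla v)\big).
\]
Because $S$ is trace-free, $|\nabla P|^2\leq4\,\frac{m-1}{m}\,|S|^2P/v$. With $\kappa=\frac{m-1}{2m}$, this yields
\begin{equation}\label{eq:obata}
\diver(u^2\nabla P^\kappa)\geq\frac{2\kappa}{m^2}\,P^{\kappa-1}v^{1-m}|S|^2.
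\end{equation}

Let $t>0$ be a small regular value of $u$. The set $\{u\geq t\}$ is compact, and $P\leq Cv=Ct^{-1/\nu}$ on its boundary. Integrating by parts twice,
\begin{align*}
\int_{u>t}\Big(1-\frac tu\Big)\diver(u^2\nabla P^\kappa)&=t\int_{u>t}P^\kappa\Delta u+t\int_{u=t}P^\kappa|\nabla u|\\
&\leq C\,t^{1-\kappa/\nu}\int_M|\Delta u|.
\end{align*}
Since $\kappa<\frac12\leq\nu$, the right side tends to $0$ with $t$. By \eqref{eq:obata}, $S\equiv0$. Hence $P$ is a positive constant and $\nabla^2v=\frac12Pg$. A complete manifold carrying such a function is isometric to $\R^m$, see Tashiro \cite{tashiro}. Then $v=\frac1P+\frac P4|x-x_0|^2$, which is the stated formula with $\lambda=2/P$. This completes the proof of the Main Theorem.

To deduce the Corollary, note that $N\times\Hyp^b$ has scalar curvature $(a-b)(m-1)$. So its Yamabe equation is the equation in (A), and for functions on $\Hyp^b$ this equation does not involve $N$. This proves (i). The cone is conformal to $N\times\R$ by a radial factor, which gives (ii). Finally, (iii) is a special case of (B).\qed

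\begin{remark}
Case (A) leaves out $N=\Sph^a$ with $X$ noncompact. If $X$ is hyperbolic, the classical reflection argument applies. For general $X$ we expect the round metrics on $\Sph^a\times\Hyp^b$ to be the only solutions that depend on the first factor, but we have not proved this.
\end{remark}

\begin{remark}
For the Yamabe equation with $b\geq2$, case (A) requires the Einstein constants of the two factors to match those of $\Sph^a\times\Hyp^b$. For other ratios we have only the following local statement, which covers the branches of \cite{bps}. \emph{Let $N^a$ and $X^b$ be closed, with $a,b\geq2$, $\Ric_N=a-1$ and $\Ric_X=\rho<a$. Then no solutions depending on $N$ bifurcate from solutions that are constant along $N$.}

To see this, put $\gamma^2=\frac{a-\rho}{m-1}$, so that $2J=a-b\gamma^2=\rho+(a-1)\gamma^2$. Let $\varphi$ solve \eqref{eq:phi} on $X$. At a positive maximum $q$ of $|\nabla\varphi|^2$, we have
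\[
|\nabla^2\varphi|^2\geq\frac{(\Delta\varphi)^2}{b-1}\geq2q\Delta\varphi-(b-1)q^2,
\]
so Bochner's formula gives $q\leq\gamma^2$. Thus, with $v=e^\varphi$, the function $Y=\gamma^2v^2-|\nabla v|^2$ is nonnegative.

Set $\mathcal D=\Delta-m\nabla\varphi\cdot\nabla$, $V=b\gamma^2-\Delta v/v$ and $T=\nabla^2v-\gamma^2v\,g_X$. Bochner's formula also gives $\frac12\mathcal DY=VY-|T|^2$, whence
\[
(-\mathcal D+V)\sqrt{Y+\eps}\geq\frac{\eps V+|T|^2}{\sqrt{Y+\eps}}\qquad\text{for }\eps>0.
\]
Integrate against the first eigenfunction of $-\mathcal D+V$, with weight $v^{-m}$, and let $\eps\to0$. Since $T\not\equiv0$, the first eigenvalue is positive.

On an eigenspace of $-\Delta_N$ with eigenvalue $\lambda>0$, the linearization of the equation for $v$ is $-\mathcal D+V+\lambda-a$. By Lichnerowicz's theorem $\lambda\geq a$, so this operator is invertible. The claim follows from the implicit function theorem.
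\end{remark}

\end{document}
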